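\documentclass[a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{ejem}[defin]{Example}
\newtheorem{teo}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lema}[defin]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dn}{\downarrow}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}

\title[Reduction of Singularities in Families]{Reduction of Singularities of Analytic Families of Planar Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An analytic family of planar vector fields is a vector field tangent to the two-dimensional fibres of a submersion. Denkowska and Roussarie conjectured in 1991 that its singular points can be made elementary by weighted blowing-ups compatible with the fibration, and Panazzolo settled the nilpotent case. We prove the conjecture for any number of parameters and for arbitrary singular points, isolated or not. Over a neighbourhood of a compact set, finitely many weighted blowing-ups with closed centers turn the fibration into a monomial one, and the vector field into the product of a monomial and an elementary vector field.
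\end{abstract}

\section{Introduction}

By an {\em analytic family of planar vector fields} we mean a real analytic submersion $\pi:M\to\Lambda$ with two-dimensional fibres, together with an analytic vector field $v$ tangent to the fibres and not identically zero on any component of $M$. In coordinates,
$$
v=A(x,y,\lambda)\,\partial_x+B(x,y,\lambda)\,\partial_y .
$$
Examples are the unfoldings of planar singularities, the slow-fast systems in two variables, and the polynomial vector fields of a given degree on the Poincar\'e sphere. A point $p$ is {\em elementary} if $v(p)\neq0$, or if the linear part at $p$ of the restriction of $v$ to the fibre has a non-zero eigenvalue.

The isolated singular points of a single planar vector field become elementary after finitely many point blowing-ups (Seidenberg \cite{Sei}). This procedure does not depend well on parameters, since singular points split and may fill curves in special fibres. Denkowska and Roussarie \cite{DR} proposed to blow up phase variables and parameters together, with weights, in the category of manifolds with corners. The fibration then becomes a two-dimensional foliation which is singular along the boundary. Their method also allows changes of parameter space and divisions of the vector field. They asked whether it always succeeds (see also \cite[Chapter 6]{Rou}).

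\vspace{.2cm}
{\bf Desingularization Conjecture \cite{DR}.} Near a compact set, every analytic family of planar vector fields can be transformed by finitely many of these operations into a foliated vector field with only elementary singular points.
\vspace{.2cm}

The conjecture is the first step of Roussarie's approach to the bifurcation of limit cycles, and particular instances of it are the basis of the blow-up method for slow-fast systems \cite{DuR}. In \cite{DR} the method is used to reduce to families whose zero set has codimension at least two. Trifonov \cite{Tri} obtained a reduction of a different kind, in which singular perturbations remain (see \cite{Kal}). The closest result is due to Panazzolo \cite{Pan1}, who desingularized the families whose singular points have non-zero linear part. The reduction theorems for vector fields in dimension three \cite{Pan2,MP} apply to the total space when there is one parameter, but their statements do not concern the fibration. A uniform bound for the number of limit cycles of polynomial vector fields has recently been announced in \cite{O}, by a method that does not pass through desingularization. As far as we know, the conjecture has remained open.

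There are two obstacles. First, the foliation must stay under control, although its leaves drop in dimension along the boundary. Second, the usual theory of maximal contact is made for ideals. A weighted blowing-up divides the two components of $v$ by different powers of the exceptional equation, so they cannot be replaced by the ideal they generate.

\strut

We prove the conjecture in the following form, in which no change of parameter space is needed.

\begin{teo}[Reduction of Singularities in Families]\label{th:main}
Let $(M,\pi,v)$ be an analytic family of planar vector fields and let $L\subset M$ be compact. There are a neighbourhood $M_0$ of $L$ and a finite sequence of weighted blowing-ups with closed smooth centers
$$
\sigma: M_r\longrightarrow M_{r-1}\longrightarrow\cdots\longrightarrow M_0,
$$
which is an isomorphism over the elementary points, with the following property. Each $q\in M_r$ has an integer $m\in\{0,1,2\}$ and centered coordinates $(x_1,\ldots,x_{2-m},t)$, in which the boundary is defined by the product of some of the $t_j$, such that:
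\begin{enumerate}
\item[(a)] Outside the boundary, the tangent planes of the fibres of $\pi\circ\sigma$ are spanned by the fields $\partial_{x_i}$ and by $m$ diagonal fields
$$
\theta_l=\textstyle\sum_jc_{lj}\,t_j\partial_{t_j},\qquad c_{lj}\in\mathbb{Z},\quad 1\le l\le m .
$$
The columns of $(c_{lj})$ that correspond to boundary coordinates have rank $m$.
\item[(b)] We have $\sigma^*v=\phi\,\bar v$, where $\phi$ is a monomial in the boundary coordinates times a positive unit, and $\bar v$ is an analytic vector field of the form
$$
\begin{array}{lll}
m=0: & A\,\partial_{x_1}+B\,\partial_{x_2}, & \text{elementary at } q;\\
m=1: & A\,\theta_1+B\,\partial_{x_1}, & (A,B,\partial_{x_1}B)(q)\neq 0;\\
m=2: & A\,\theta_1+B\,\theta_2, & (A,B)(q)\neq0 .
\end{array}
$$
\end{enumerate}
Statement (a) also holds on every intermediate $M_i$.
\end{teo}

By (a), the fibres are locally level sets of Laurent monomials. In each case of (b), either $\bar v(q)\ne0$ or the linear part of $\bar v$ has a non-zero eigenvalue. Periodic orbits consist of elementary points, so they lift to $M_r$, where they can only accumulate on points of these three types. Centers of codimension one are allowed, and they play the role of the divisions.

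The proof is constructive. At each step we blow up the locus where an invariant is worst, and the invariant is the list of weights itself. This scheme comes from the weighted resolution of varieties by Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ}, and from its logarithmic version by Quek \cite{Que}. To deal with the first obstacle we use W{\l}odarczyk's presentation of a weighted blowing-up as a quotient \cite{Wlo}. Abramovich, Belotto da Silva, Temkin and W{\l}odarczyk \cite{ABTW}, in their principalization of ideals on foliated manifolds, observed that a regular foliation stays regular in this presentation. We also take from them the idea of weighting the leaf variables first. Newton polygons of vector fields are used as in \cite{Pel,Pan1}. The new ingredient deals with the second obstacle: it is a maximal contact statement for families of planar vector fields (Proposition \ref{prop:contact}). We give complete proofs and do not rely on any of these resolution theorems.

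\strut

Section 2 fixes the language of weighted charts and blowing-ups. In Section 3 we define the invariant, compute it in suitably prepared charts, and deduce that it is semicontinuous, that it determines a center, and that it cannot increase forever. In Section 4 we show that it increases under blowing-up, and we obtain Theorem \ref{th:main} by passing to a quotient.

\section{Preliminaries}

Manifolds are real analytic and may have corners. We write $\R_+=[0,\infty)$. A coordinate of a chart is {\em free} if it ranges in $\R$, and it is a {\em boundary coordinate} if it ranges in $\R_+$.

\subsection{Weighted Charts}

A {\em weighted chart} at $p$ is a chart $\xi=(\xi_i)$ centered at $p$, together with weights $w_i\in\R_+$. The monomial $\xi^\alpha$ has weight $\langle w,\alpha\rangle$. The {\em order} $\nu(f)$ of a germ $f$ is the least weight of a monomial in its Taylor series. The function $\nu$ is a valuation, and it does not decrease when a coordinate is set equal to zero. The order of a vector field is
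$$
\nu(D)=\min_i\big(\nu(D\xi_i)-w_i\big).
$$
It is the largest $c$ such that $\nu(Df)\ge\nu(f)+c$ for all $f$, so it depends only on $\nu$.

\begin{lema}\label{lem:charts}
Let $(\xi,w)$ be a weighted chart at $p$, with order $\nu$.
\begin{enumerate}
\item[(a)] If $\tilde\xi$ is a chart centered at $p$ with $\nu(\tilde\xi_i)\ge w_i$ for all $i$, then $(\tilde\xi,w)$ also has order $\nu$.
\item[(b)] Let $U$ be a box (a product of intervals) around $p$, and let $C=\{\xi_i=0 \text{ whenever } w_i>0\}\subset U$. For $q\in C$, let $\nu_q$ be the order of $(\xi-\xi(q),w)$. If $f$ is analytic on $U$, then $\nu_q(f)$ does not depend on $q$.
\end{enumerate}
\end{lema}
\begin{proof}
The automorphism $f(\xi)\mapsto f(\tilde\xi)$ maps each ideal $\{\nu\ge c\}$ into itself. It maps it onto itself because the ring is noetherian, and (a) follows. For (b), expand $f$ in the coordinates of positive weight. The coefficients are analytic on the connected set $C$, so their vanishing as germs does not depend on the point.
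\end{proof}

When we {\em replace} a coordinate by another function, we are always applying (a).

\subsection{Families}

From now on, a {\em family} is a manifold $N$ with a regular two-dimensional foliation and a vector field $v$ tangent to it, not identically zero on any open set. The foliation is given by {\em foliated charts} $(x,y,t)$, where $x,y$ are free and the leaves are $t=\text{const}$. We split the {\em parameters} as $t=(z,u)$, with $z=(z_1,\ldots,z_k)$ free and $u=(u_1,\ldots,u_e)$ boundary coordinates, and we write $v=A\partial_x+B\partial_y$. Elementary points are defined as before. Vector fields tangent to the leaves are called {\em leafwise}.

The weights of $(x,y,z,u)$ are denoted by $(\rho,\eta,a,b)$, and we always take $\rho\le\eta$. The {\em degree} of a monomial of $A$ is its weight minus $\rho$. The degree of a monomial of $B$ is its weight minus $\eta$. Thus $\nu(v)\ge1$ means that all degrees are at least $1$. In that case
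\begin{equation}\label{eq:basic}
\nu(D)\ge-\eta,\qquad \nu(vf)\ge1+\rho,\qquad \nu(\dv_\Omega v)\ge1
\end{equation}
for every leafwise field $D$, every germ $f$, and every area form $\Omega=g\,dx\wedge dy$ on the leaves, $g$ being a unit. The last inequality holds because $\dv_\Omega v=A_x+B_y+(vg)/g$. A {\em leaf monomial} is a monomial $x^iy^j$ that occurs in $A|_{t=0}$ or in $B|_{t=0}$.

\subsection{Weighted Centers and Blowing-ups}\label{sec:blow}

A {\em weighted center} in a manifold $N$ is a closed set $C$ with an order function $\nu_q$ at each $q\in C$. These data must be given locally as in Lemma \ref{lem:charts}(b), by charts with rational weights that are not all zero. Fix a positive integer $\delta$ such that all the numbers $\delta w_i$ are integers, and put
$$
\xi_i=s^{\delta w_i}\xi_i',\qquad s\ge0 .
$$
Let $c\in\frac1\delta\mathbb{Z}$. If $\nu(f)\ge c$, then $f^{[c]}:=s^{-\delta c}f$ is analytic in $(\xi',s)$. Likewise, if $\nu(D)\ge c$ and $D$ is lifted so that $Ds=0$, then $D^{[c]}:=s^{-\delta c}D$ is analytic. We have
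\begin{equation}\label{eq:transform}
D^{[c]}f^{[c']}=(Df)^{[c+c']}.
\end{equation}
In particular, the transition maps between the charts $(\xi',s)$ are analytic. These charts therefore glue with $N\times\R_{>0}$ into a manifold $\widehat N$, the deformation to the weighted normal cone. The {\em vertex} over $p\in C$ is the origin of the chart $(\xi',s)$, where $\xi$ is centered at $p$.

Let $N'\subset\widehat N$ be the complement of the set $\{\xi'_i=0\text{ whenever }w_i>0\}$. The group $\R_{>0}$ acts on $\widehat N$ by $(\xi'_i,s)\mapsto(\lambda^{\delta w_i}\xi_i',s/\lambda)$, and it acts freely and properly on $N'$. Over a chart, each orbit of $N'$ meets the cylinder $\sum_{w_i>0}\xi_i'^2=1$ exactly once. The proper map $N'/\R_{>0}\to N$ is thus the usual {\em weighted blowing-up} with center $C$.

Suppose that $N$ is a family, that the charts of the center are foliated, and that $\nu_q(v)\ge1$ on $C$. Then $\widehat N$ and $N'$ are again families, with parameters $(t',s)$ and with vector field $v'=v^{[1]}$.

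\subsection{Sorted Weights}

For $b\in\R_+^e$, let $b^\dn$ be the sequence of its entries in non-increasing order, continued by zeros. Sequences are compared lexicographically.

\begin{lema}\label{lem:sorted}
Let $P\subset\R_+^e$ be a non-empty set defined by inequalities $\langle\beta,b\rangle\ge c$, where $\beta\in\mathbb{N}^e$ and $c$ belongs to a finite set $\Gamma$.
\begin{enumerate}
\item[(a)] There is a unique $b\in P$ with minimal $b^\dn$.
\item[(b)] Let $b^*\in\R_+^e$ satisfy $b^{*\dn}\le b^\dn$. If $(b^*+\lambda b)/(1+\lambda)\in P$ for some $\lambda\ge0$, then $b^*=b$.
\item[(c)] If $b_j>0$, then $nb_j=c-\sum_{b_i>b_j}\beta_ib_i$ for some $c\in\Gamma$ and some integers $n\ge1$, $\beta_i\ge0$.
\end{enumerate}
\end{lema}
\begin{proof}
By Dickson's lemma, finitely many inequalities define $P$. A minimizer $b$ exists by compactness. The functions $\Phi_\tau(b)=\sum_j\exp(\tau b_j)$ are symmetric and strictly convex. Moreover, $b^\dn<\tilde b^\dn$ implies $\Phi_\tau(b)<\Phi_\tau(\tilde b)$ for large $\tau$. Hence, if $b^*\ne b$ and $b^{*\dn}\le b^\dn$, every point strictly between $b^*$ and $b$ has sorted sequence smaller than $b^\dn$, and so it is not in $P$. This gives (a) and (b).

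For (c), lower by $\varepsilon$ the entries equal to $b_j$ and raise by $\kappa\varepsilon$ the smaller ones, with $\kappa$ large and then $\varepsilon$ small. The sorted sequence decreases, so some inequality is violated. That inequality is an equality at $b$, it involves an entry equal to $b_j$, and it involves no smaller entry.
\end{proof}

\section{The Invariant of a Family}

\subsection{Admissible Charts}

\begin{defin}
A foliated weighted chart at $p$ is {\em admissible} if $\nu(v)\ge1$ and
\begin{equation}\label{eq:integer}
\eta=0,\quad\text{or one of the numbers } 1/\eta,\ (1+\rho)/\eta \text{ is an integer.}
\end{equation}
Its {\em value} is $(\eta,\rho,a^\dn,b^\dn)$, and values are ordered lexicographically. If $p$ is not elementary, $\inv(p)$ is the least value of an admissible chart at $p$. If $p$ is elementary, we put $\inv(p)=\infty$.
\end{defin}

We prove below that the least value exists. Smaller values correspond to worse points. An elementary point has no admissible chart, since $y\partial_x$ is the only term of order at most one on the leaf that can have positive degree. Multiplying $v$ by a unit does not change $\inv$.

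\subsection{Contact Coordinates}

Let $p$ be non-elementary and let $\mu\in\{1,2,\ldots,\infty\}$ be the multiplicity at $p$ of the restriction of $v$ to the leaf. Assume in this subsection that $\mu<\infty$, and let $v_\mu$ be the lowest homogeneous part of this restriction. We consider four {\em types}:
\begin{enumerate}
\item[I.] $v_\mu=\ell^\mu W$, where $\ell$ is a linear form, $W$ is a constant field and $\ell(W)=0$.
\item[II.] $\mu\ge2$, and no complex linear form $\ell$ is such that $\ell^{\mu-1}$ divides $v_\mu$.
\item[III.] $\mu\ge2$ and $\dv v_\mu\ne0$.
\item[IV.] $\mu\ge2$, and $v_\mu$ is a constant multiple of $y^{\mu-1}(\mu x\partial_x-y\partial_y)$ in some linear coordinates.
\end{enumerate}
At least one of them holds. If $\mu=1$, we are in type I. If $\mu\ge2$ and II, III fail, then $v_\mu$ is the Hamiltonian field of a form $H$ of degree $\mu+1$, and some $\ell^{\mu-1}$ divides both partial derivatives of $H$. Then $\ell^\mu$ divides $H$. As $2\mu>\mu+1$, the form $\ell$ may be taken real, and we are in type I or IV. Type I excludes the other three. We fix one type that holds at $p$, and we put
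$$
\eta(r)=\frac{1+r}{\mu}\ \text{ in type I},\qquad \eta(r)=\frac1{\mu-1}\ \text{ in the other types}.
$$

The symbol $\mathcal{D}^n$ will stand for any composition of $n$ leafwise vector fields.

\begin{defin}\label{def:contact}
A coordinate $y$ of a foliated chart centered at $p$ is a {\em contact coordinate} if the following holds.
\begin{itemize}
\item In types I and II: $y=\mathcal{D}^{\mu-1}(vf)$ for some germ $f$.
\item In type III: $y=\mathcal{D}^{\mu-2}(\dv_\Omega v)$ for some area form $\Omega$ on the leaves.
\item In type IV: there are a centered foliated chart $(X,y,t)$ and germs $G=\mathcal{D}^{\mu-2}(vf)$ and $K=\mathcal{D}^{\mu-2}(vG)$ such that
$$
G=Xy-\gamma(t),\qquad \partial_X\partial_y^2K(p)\ne0 .
$$
\end{itemize}
\end{defin}

Contact coordinates exist. In types I and II, a component of $v$ has multiplicity $\mu$ on the leaf. In type III, the divergence has multiplicity $\mu-1$ on the leaf. In type IV, use the coordinates that define the type, and put $G=\partial_y^{\mu-2}(vx)$ and $K=\partial_y^{\mu-2}(vG)$. On the leaf, their lowest parts are non-zero multiples of $xy$ and $xy^2$. The Morse lemma with parameters, applied to $G$, gives the required chart.

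In type I, the linear part of a contact coordinate on the leaf is proportional to $\ell$. Hence $v_\mu$ is a multiple of $y^\mu\partial_x$.

\begin{prop}\label{prop:contact}
Let $y$ be a contact coordinate at $p$. There is a neighbourhood $U$ of $p$ with the following property. Consider an admissible chart $(\tilde x,\tilde y,\tilde t)$ at $q\in U$, with order $\tilde\nu$ and leaf weights $\tilde\rho\le\tilde\eta$. Assume that $(\mu-1)\tilde\eta\le1$, with strict inequality in type I. Then
$$
\tilde\eta=\eta(\tilde\rho)\qquad\text{and}\qquad \tilde\nu(y)\ge\tilde\eta .
$$
\end{prop}
\begin{proof}
{\em Type I.} By \eqref{eq:basic} we have $\tilde\nu(y)\ge1+\tilde\rho-(\mu-1)\tilde\eta$. One more derivative gives $0=\tilde\nu(\partial_yy)\ge1+\tilde\rho-\mu\tilde\eta$. Therefore
$$
\mu-1<1/\tilde\eta\le(1+\tilde\rho)/\tilde\eta\le\mu .
$$
Condition \eqref{eq:integer} forces $\mu\tilde\eta=1+\tilde\rho$, and both claims follow.

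In the other types, suppose first that $(\mu-1)\tilde\eta<1$. Every term of order at most $\mu$ on the leaf, except $\tilde y^\mu\partial_{\tilde x}$, has degree at most $(\mu-1)\tilde\eta<1$. So the $\mu$-jet of $v$ along the leaf at $q$ has the form $\ell^\mu W$ with $\ell(W)=0$, where $W$ may be zero. These jets form a closed set that does not contain the jet at $p$. Hence, for $U$ small, $\tilde\eta$ equals $\eta:=1/(\mu-1)$. It remains to bound $\tilde\nu(y)$.

{\em Type III.} By \eqref{eq:basic}, $\tilde\nu(y)\ge1-(\mu-2)\eta=\eta$.

{\em Type II.} By \eqref{eq:basic}, $\tilde\nu(y)\ge\tilde\rho$, so it suffices to show that $\tilde\rho=\eta$. Suppose that $0<\tilde\rho<\eta$. The only terms of order at most $\mu$ on the leaf with degree at least $1$ are then
\begin{equation}\label{eq:three}
\tilde y^\mu\partial_{\tilde x},\qquad \tilde x\tilde y^{\mu-1}\partial_{\tilde x},\qquad \tilde y^\mu\partial_{\tilde y}.
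\end{equation}
So the $\mu$-jet at $q$ is homogeneous of order $\mu$ and divisible by some $\ell^{\mu-1}$. This is again a closed condition that fails at $p$.

Suppose that $\tilde\rho=0$. Then $\tilde y^{\mu-1}$ divides $v$ on the leaf of $q$. In a fixed chart at $p$, the derivatives of order $\mu-2$ of $A$ and $B$ with respect to $(x,y)$ therefore vanish along a curve of that leaf. On the leaf of $p$, the quadratic parts of these derivatives have no common complex zero except the origin, by the definition of type II. So their complex zero set meets the leaf of $p$ in an isolated point, and it meets nearby leaves in finite sets. This excludes $\tilde\rho=0$ for $U$ small.

{\em Type IV.} We use the chart $(X,y,t)$ and assume that $\partial_X\partial_y^2K\neq 0$ on $U$. By \eqref{eq:basic},
$$
\tilde\nu(G)\ge\eta+\tilde\rho,\qquad \tilde\nu(K)\ge2\eta+\tilde\rho .
$$
Hence $X=\partial_yG$ and $y=\partial_XG$ have order at least $\tilde\rho$. This settles the case $\tilde\rho=\eta$.

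Suppose that $0<\tilde\rho<\eta$. On the leaf, the $3$-jet of $K$ at $q$ is a cubic form divisible by $\tilde y^2$. Since $\partial_X\partial_y^2K(q)\ne0$, the differentials of $X$ and $\tilde y$ are independent along the leaf, and we may replace $\tilde x$ by $X$. Setting $X=0$ in $G$ gives $\tilde\nu(\gamma)\ge\eta+\tilde\rho$. Then $\tilde\nu(y)=\tilde\nu(G+\gamma)-\tilde\nu(X)\ge\eta$.

Suppose finally that $\tilde\rho=0$. On the leaf of $q$, the function $K$ is divisible by $\tilde y^2$. It is not divisible by $X^2$ along $\{X=0\}$, since $\partial_X\partial_y^2K\ne0$. So the curve $\tilde y=0$ of this leaf is not contained in $\{X=0\}$. By Lemma \ref{lem:charts}(b), we may move $q$ along this curve and assume that $X(q)\ne0$. We can then replace $(\tilde x,\tilde y)$ by $(X-X(q),G)$. The first two coefficients of the expansion of $K$ in powers of $G$ are
$$
K(X,\gamma/X,t)\qquad\text{and}\qquad X^{-1}\partial_yK(X,\gamma/X,t),
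$$
and their orders are at least $2\eta$ and $\eta$ respectively.

Write $K=\sum K_{ij}(t)X^iy^j$, and take $U$ inside a polydisc of convergence with radius $\varepsilon$ in $X$ and $y$. The two functions above are holomorphic on $\{|\gamma(t)|/\varepsilon<|X|<\varepsilon\}$, which contains the point $(X(q),t(q))$. Their Taylor coefficients in $\tilde t$ of weight less than $2\eta$, respectively $\eta$, vanish for $X$ near $X(q)$. Hence they vanish on the whole annulus. The residues in $X$ of the two functions,
$$
R_0=\sum_{j\ge1}K_{j-1,j}\,\gamma^j,\qquad R_1=\sum_{j\ge1}jK_{j-1,j}\,\gamma^{j-1},
$$
therefore satisfy $\tilde\nu(R_0)\ge2\eta$ and $\tilde\nu(R_1)\ge\eta$. Now
$$
\gamma R_1-R_0=\gamma^2\,(K_{12}+2K_{23}\gamma+\cdots),
$$
and the last factor does not vanish on $U$ if $U$ is small. We get $2\tilde\nu(\gamma)\ge\min\{2\eta,\ \eta+\tilde\nu(\gamma)\}$, that is, $\tilde\nu(\gamma)\ge\eta$. So $y=(G+\gamma)/X$ has order at least $\eta$.
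\end{proof}

\subsection{Prepared Charts}

Expand $A$ and $B$ in the variables $x,y,z_1,\ldots,z_{l-1}$. The coefficient $g(z_l,\ldots,z_k,u)$ of a monomial is called an {\em $l$-coefficient}. Its {\em deficit} is $1$ minus the degree of that monomial. The positive deficits lie in a finite set determined by $\rho,\eta,a_1,\ldots,a_{l-1}$.

\begin{defin}
An admissible chart at $p$, with $a_1\ge\cdots\ge a_k$, is {\em prepared} if it satisfies the following conditions.
\begin{enumerate}
\item[(P1)] If $\mu=\infty$, then $\eta=\rho=0$. Otherwise $y$ is a contact coordinate and $\eta=\eta(\rho)$, with $\rho<\eta$ in type I and $\rho=\eta$ in type II.
\item[(P2)] If $\rho>0$, some $F\in\{A,B\}$ has a leaf monomial $x^iy^j$ of degree $1$, with $i\ge1$ and $j\le\mu$, such that $\partial_x^{i-1}\partial_y^jF|_{y=0}$ is $x$ times a unit. Moreover, the degree of this monomial for the weights $(r,\eta(r))$ is a strictly increasing function of $r$.
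\item[(P3)] If $a_l>0$, then $z_l=D_1\cdots D_{n-1}g$ for some $n\ge1$ and some $l$-coefficient $g$ of deficit $na_l$. Here the $D_i$ are combinations of $\partial_{z_l},\ldots,\partial_{z_k}$ whose coefficients depend only on $(z_l,\ldots,z_k,u)$.
\item[(P4)] Among all boundary weights that make the chart admissible, the other weights being fixed, $b$ has minimal $b^\dn$.
\end{enumerate}
\end{defin}

\begin{prop}\label{prop:exist}
Every non-elementary point has a prepared chart, and the weights of a prepared chart are rational.
\end{prop}
\begin{proof}
{\em Step 1: the leaf coordinates.} If $\mu=\infty$, take any foliated chart and $\eta=\rho=0$. Otherwise, take a contact coordinate $y$. Consider the weights $(r,\eta(r))$ for $0\le r\le1/(\mu-1)$, or for all $r\ge0$ if $\mu=1$. In this range $r\le\eta(r)$.

Every leaf monomial $x^iy^j$ has $i+j\ge\mu$. Those with $j>\mu$ have degree at least $1$ in the whole range. So do those with $i=0$, because $y^\mu\partial_y$ does not occur in type I. The degree of any other leaf monomial is a non-decreasing affine function of $r$. If $\mu\ge2$, it equals $(i+j-1)/(\mu-1)\ge1$ at the right end of the range. In type I these other monomials have $i+j>\mu$, so their degrees increase strictly and exceed $1$ before the end of the range.

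For each $j\le\mu$ and each component, only the least $i$ matters. Hence there is a least $r=\rho$ for which all leaf monomials have degree at least $1$. In type I we have $\rho<\eta(\rho)$. In type II we have $\rho=\eta(\rho)$, since otherwise $v_\mu$ would be a combination of terms as in \eqref{eq:three}. Condition \eqref{eq:integer} holds.

If $\rho>0$, minimality gives a leaf monomial $x^iy^j$ of some $F$, with $i\ge1$ and $j\le\mu$, whose degree is strictly increasing and equals $1$ at $\rho$. The monomial $x^{i-1}y^j$ has smaller degree, so it does not occur. Thus $\partial_x^{i-1}\partial_y^jF|_{y=0}$ is a unit times $x-\psi(t)$, with $\psi(0)=0$. Take $x-\psi(t)$ as the new $x$. This changes neither $A$, $B$, $\partial_x$, $\partial_y$ nor the leaf monomials, and it gives (P2).

{\em Step 2: the free parameters.} Suppose that $z_1,\ldots,z_{l-1}$ have been chosen, with positive weights. For an $l$-coefficient $g$ of deficit $c>0$, let $n(g)\le\infty$ be the multiplicity of $g|_{u=0}$ at the origin. If $l=1$, then $n(g)\ge1$ by Step 1. If $l>1$, then $g$ is the coefficient of some $z_{l-1}^\alpha$ in an $(l-1)$-coefficient of deficit $c+\alpha a_{l-1}$. The choice of $a_{l-1}$ below then gives $n(g)\ge c/a_{l-1}$. Put
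$$
a_l=\max_g\ c/n(g),
$$
where $g$ runs over the $l$-coefficients with deficit $c>0$. The maximum exists because $c$ takes finitely many values, and $a_l\le a_{l-1}$ when $l>1$.

If $a_l=0$, give weight zero to $z_l,\ldots,z_k$ and stop. Otherwise choose $g$ attaining the maximum. Some derivative of $g$ of order $n(g)-1$ in $z_l,\ldots,z_k$ vanishes at $p$ and has non-zero differential on $u=0$. After a permutation of $z_l,\ldots,z_k$, take it as the new $z_l$. This preserves the multiplicities $n(g)$ and the conditions already obtained, and it gives (P3) for $l$.

{\em Step 3: the boundary.} After Step 2, every monomial of $A$ or $B$ that does not involve $u$ has degree at least $1$. So the set $P$ of boundary weights that make the chart admissible is non-empty. It has the form considered in Lemma \ref{lem:sorted}, with $\Gamma$ the set of positive deficits. We take its minimizer $b$.

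Rationality follows successively from (P1), (P2), (P3) and Lemma \ref{lem:sorted}(c).
\end{proof}

\begin{ejem}
For the Bogdanov--Takens family $y\partial_x+(x^2+\lambda_1+y(\lambda_2+x))\partial_y$, the weights of $(x,y,\lambda_1,\lambda_2)$ are $(2,3,4,1)$. For the slow-fast family $(y-x^2)\partial_x+\epsilon(\lambda-x)\partial_y$, the weights of $(x,y-x^2,\epsilon,\lambda)$ are $(1,2,2,1)$. These are the weights classically used for the two families (see \cite{Rou,DuR}).
\end{ejem}

\subsection{Semicontinuity and the Canonical Center}

\begin{prop}\label{prop:optimal}
Consider a prepared chart at $p$, with value $\iota$. There is a box $U$ around $p$ with the following property, where $C$ and $\nu_q$ are as in Lemma \ref{lem:charts}(b). If an admissible chart at $q\in U$ has value at most $\iota$, then its value is $\iota$, the point $q$ lies in $C$, and its order is $\nu_q$.

Consequently $\inv$ is well defined, $\inv\ge\iota$ on $U$, and equality holds exactly on $C$.
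\end{prop}
\begin{proof}
Choose $U$ so that Proposition \ref{prop:contact} applies, the identities in (P2) and (P3) hold on $U$, and $\partial_x^i\partial_y^jF$ in (P2) does not vanish. We mark with tildes the data of the chart at $q$. We shall replace its coordinates one at a time by those of the prepared chart.

{\em Step 1: the leaf coordinates.} If $\mu=\infty$, then $\tilde\eta=\tilde\rho=0$, and we replace $\tilde x,\tilde y$ by $x-x(q)$, $y-y(q)$.

Let $\mu<\infty$. We have $\tilde\eta\le\eta$, and in type I the inequality $\rho<\eta$ gives $(\mu-1)\eta<1$. By Proposition \ref{prop:contact}, $\tilde\eta=\eta(\tilde\rho)$ and $\tilde\nu(y)\ge\tilde\eta>0$. If $\tilde\rho<\tilde\eta$, then $\partial_{\tilde x}y(q)=0$, and so $\partial_{\tilde y}y(q)\ne0$. If $\tilde\rho=\tilde\eta$, the same conclusion holds after possibly interchanging $\tilde x$ and $\tilde y$. So we may replace $\tilde y$ by $y$.

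Next, $\tilde x|_{y=0}$ is a unit times $x-\psi(t)$, for some germ $\psi$ at $q$. As $\tilde\rho\le\tilde\eta$, we may replace $\tilde x$ by $x-\psi(t)$. In the resulting chart, the components of $v$ are still $A$ and $B$.

If $\rho>0$, the monomial of (P2) is also a leaf monomial at $q$. Its degree is at least $1$, so $\tilde\rho\ge\rho$. This inequality is trivial if $\rho=0$. Since $\eta(r)$ is non-decreasing and the value at $q$ is at most $\iota$, we get $(\tilde\eta,\tilde\rho)=(\eta,\rho)$. If $\rho>0$, then $\partial_x^{i-1}\partial_y^jF|_{y=0}$ has order at least $\rho$, so (P2) gives $\tilde\nu(x)\ge\rho$. In both cases we may replace $\tilde x$ by $x-x(q)$.

{\em Step 2: the free parameters.} The boundary coordinates at $q$ are, up to units, the $u_j$ that vanish at $q$. We replace them by these $u_j$. Order the free parameters at $q$ so that $\tilde a_1\ge\tilde a_2\ge\cdots$.

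Assume that $\tilde z_i=z_i$ and $\tilde a_i=a_i$ for $i<l$, and that $a_l>0$. Then $\tilde a_l\le a_l$. For $i\ge l$, replace $\tilde z_i$ by its restriction to $z_1=\cdots=z_{l-1}=0$. This is allowed, because the difference has order at least $a_{l-1}\ge\tilde a_i$. These $\tilde z_i$, together with the boundary coordinates at $q$, now form a chart of the space of the variables $(z_l,\ldots,z_k,u)$.

Take $g$ and $D_1,\ldots,D_{n-1}$ as in (P3). Admissibility gives $\tilde\nu(g)\ge na_l$. Here, if $x$ or $y$ has weight zero, we first move $q$ to the point where that coordinate vanishes, by Lemma \ref{lem:charts}(b). The fields $D_1,\ldots,D_{n-1}$ and $\partial_{z_l}$ kill $z_1,\ldots,z_{l-1}$ and $u$. So they are combinations of the $\partial_{\tilde z_i}$ with $i\ge l$, and they have order at least $-\tilde a_l$. Hence
$$
\tilde\nu(z_l)\ge na_l-(n-1)\tilde a_l,\qquad 0=\tilde\nu(\partial_{z_l}z_l)\ge na_l-n\tilde a_l .
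$$
It follows that $\tilde a_l=a_l$ and $\tilde\nu(z_l)\ge a_l$. For some $i\ge l$, the linear monomial $\tilde z_i$ occurs in $z_l$, and then necessarily $\tilde a_i=a_l$. After renumbering, we replace $\tilde z_l$ by $z_l$.

Once the positive $a_l$ are exhausted, the inequality $\tilde a^\dn\le a^\dn$ shows that the remaining free parameters at $q$ have weight zero. We replace them by translates of the remaining $z_i$ and of the $u_j$ that do not vanish at $q$.

{\em Step 3: the boundary.} The order $\tilde\nu$ is now given by the translate to $q$ of the prepared chart, with weights $(\rho,\eta,a,\tilde b)$, where $\tilde b_j=0$ if $u_j(q)\ne0$. By Lemma \ref{lem:charts}(b), these weights are also admissible at $p$. Since $\tilde b^\dn\le b^\dn$, condition (P4) and Lemma \ref{lem:sorted}(a) give $\tilde b=b$. This proves the first assertion.

Conversely, at each $q\in C$ the translated chart is admissible with value $\iota$, by Lemma \ref{lem:charts}(b). Together with Proposition \ref{prop:exist}, this gives the last assertion.
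\end{proof}

\begin{lema}\label{lem:acc}
Fix $n_0$. Among the invariants of non-elementary points of arbitrary families, those with at most $n_0$ positive entries contain no infinite strictly increasing sequence.
\end{lema}
\begin{proof}
If $\Gamma$ is a finite set of non-negative numbers, the set $\{c/n: c\in\Gamma,\ n\ge1\}$ contains no infinite strictly increasing sequence. Consider a non-decreasing sequence of invariants, computed in prepared charts.

Once $\eta$ is positive, $\mu\le1+1/\eta$ is bounded. In types II--IV we have $1/\eta=\mu-1$. In type I with $\rho=0$ we have $1/\eta=\mu$. In type I with $\rho>0$, the monomial of (P2) gives
$$
\frac1\eta=\mu-\frac{\mu-j}{i}\quad\text{if } F=A,\qquad \frac1\eta=\mu-\frac{\mu+1-j}{i+1}\quad\text{if }F=B .
$$
So $\eta$ stabilizes.

Each later entry has the form $c/n$, with $c$ in a finite set determined by the previous entries. For $\rho$ this follows from (P1) in type I and from (P2) in the other types. For $a^\dn$ it follows from (P3), and for $b^\dn$ from Lemma \ref{lem:sorted}(c). So the entries stabilize one after another. Only the first $n_0$ entries of $a^\dn$ and of $b^\dn$ can be non-zero, so the sequence stabilizes.
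\end{proof}

\section{Reduction of Singularities via Canonical Centers}

\subsection{Behaviour of the Invariant under Blowing-up}

Let $N$ be a family on which $\inv$ has a minimum $\iota<\infty$. By Proposition \ref{prop:optimal} and the openness of the set of elementary points, $C=\{\inv=\iota\}$ is closed. The prepared charts make it a weighted center, whose order functions do not depend on any choice. The weights are not all zero, because $v$ does not vanish on an open set. We call $C$ the {\em canonical center}, and we form $\widehat N$, $N'$ and $v'$ as in Section \ref{sec:blow}.

\begin{lema}\label{lem:vertex}
Let $(x,y,z,u)$ be a prepared chart at $p\in C$. Then $(x',y',z',u',s)$, with the same weights and with weight zero for $s$, is a prepared chart for $v'$ at the vertex over $p$.
\end{lema}
\begin{proof}
The components of $v'$ are $A^{[1+\rho]}$ and $B^{[1+\eta]}$. Each monomial of degree $c$ is multiplied by $s^{\delta(c-1)}$, so the new chart is admissible. Its leaf monomials are the old ones of degree exactly $1$. In particular, $\mu=\infty$ is preserved.

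Let $\mu<\infty$. In types I and II, all terms of $v_\mu$ have degree $1$. In types III and IV, the only term of $v_\mu$ that can be lost is $y^\mu\partial_x$. This happens only if $\rho<\eta$, and then $v_\mu$ is a combination of terms as in \eqref{eq:three}. Deleting that term does not change the divergence. In type IV it leaves a non-zero multiple of $y^{\mu-1}(\mu x\partial_x-y\partial_y)$. So the vertex has the same $\mu$ and the same type as $p$.

We check that $y'=y^{[\eta]}$ is a contact coordinate. In Definition \ref{def:contact}, we may subtract $f(0,0,t)$ from $f$, so that $\nu(f)\ge\rho$. Substitute $f^{[\rho]}$ for $f$, $v'$ for $v$, $s^{-\delta(\rho+\eta)}\Omega$ for $\Omega$, and $D^{[-\eta]}$ for each leafwise field $D$. By \eqref{eq:transform}, we obtain the required expression for $y'$ in types I, II and III.

In type IV, we obtain the required expressions for $G'=G^{[\eta+\rho]}$ and $K'=K^{[2\eta+\rho]}$. We have $\nu(X)\ge\rho$ by \eqref{eq:basic}, so $X$ can replace $x$. With $X'=X^{[\rho]}$, the system $(X',y',t',s)$ is then a chart at the vertex. Moreover $G'=X'y'-\gamma^{[\eta+\rho]}$, and $\partial_{X'}\partial_{y'}^2K'$ is the pull-back of $\partial_X\partial_y^2K$. This proves (P1).

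The identities in (P2) and (P3) are also preserved by \eqref{eq:transform}. For (P3) we use $g^{[na_l]}$ and $D_i^{[-a_l]}$. These fields are analytic because $z_l,\ldots,z_k$ have weights at most $a_l$.

It remains to check (P4). An inequality $\langle\beta,\cdot\rangle\ge c$ defining the set $P$ at $p$ becomes, for weights $(b^*,b_s)$ on $(u',s)$,
$$
\langle\beta,b^*\rangle+\delta b_s\big(\langle\beta,b\rangle-c\big)\ge c .
$$
So, if $(b^*,b_s)$ is admissible, then $(b^*+\delta b_sb)/(1+\delta b_s)\in P$. If in addition $(b^*,b_s)^\dn\le b^\dn$, then $b^{*\dn}\le b^\dn$. Lemma \ref{lem:sorted}(b) gives $b^*=b$, and hence $b_s=0$.
\end{proof}

\begin{prop}\label{prop:increase}
We have $\inv>\iota$ at every point of $N'$. The points of $N'$ over elementary points of $N$ are elementary.
\end{prop}
\begin{proof}
The part $s>0$ of $N'$ is $(N\setminus C)\times\R_{>0}$, and there $v'$ is a unit times $v$. A prepared chart for $v$ remains prepared when $s$ is added as a free parameter of weight zero. So the invariant of such a point equals that of its image in $N\setminus C$.

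Let $q\in N'$ have $s=0$, and let $p\in C$ be its image. The action of $\R_{>0}$ preserves the foliation and multiplies $v'$ by constants, so it preserves $\inv$. It moves $q$ arbitrarily close to the vertex over $p$, while some coordinate of positive weight remains non-zero. Lemma \ref{lem:vertex} and Proposition \ref{prop:optimal} give $\inv(q)>\iota$.
\end{proof}

\subsection{Diagonal Actions and Their Quotients}

Let $T=\R_{>0}^h$ act analytically, freely and properly on a family $N$. Assume that it preserves the foliation and multiplies $v$ by positive constants. We identify its Lie algebra $\ft=\R^h$ with the corresponding vector fields on $N$. The action is {\em diagonal} if near each $p$ there is a system of parameters $(t_j)$, not necessarily centered at $p$, such that:
\begin{itemize}
\item $\zeta t_j=\chi_j(\zeta)t_j$ for all $\zeta\in\ft$, where the {\em characters} $\chi_j$ are rational linear forms;
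\item the characters of the boundary coordinates and of the $t_j$ with $t_j(p)\neq0$ together span $\ft^*$.
\end{itemize}

Such a system can be normalized. Choose parameters $t_1,\ldots,t_l$, non-zero at $p$, whose characters form a basis of the span of the characters of all the parameters that are non-zero at $p$. After changing signs, they are positive. Let $\ft_0$ be the common kernel of these characters, and let $\ft_1$ be a rational complement. Multiply each remaining parameter by a monomial in $t_1,\ldots,t_l$ with rational exponents, so that $\ft_1$ kills it. Those that are non-zero at $p$ are then killed by $\ft$, and we subtract their values.

We obtain a {\em normal system} $(t_1,\ldots,t_l,\bar t)$ with $\bar t(p)=0$. The algebra $\ft_1$ acts only on $t_1,\ldots,t_l$, where it spans all directions. The algebra $\ft_0$ acts only on $\bar t$, and the characters of the boundary coordinates span $\ft_0^*$.

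\begin{lema}\label{lem:equiv}
Assume that the action is diagonal and that $\inv$ has a finite minimum. Then $T'=T\times\R_{>0}$ acts diagonally on $N'$, and $N'/T'\to N/T$ is a weighted blowing-up with center $C/T$.
\end{lema}
\begin{proof}
The group $T$ preserves the canonical center and its order functions. So its action lifts to $\widehat N$, fixing $s$ and commuting with $\R_{>0}$. The action of $T'$ on $N'$ is free and proper, because this holds for $T$ on $N$ and for $\R_{>0}$ on $N'$. It preserves the foliation and multiplies $v'$ by positive constants.

Take a prepared chart $\xi$ at $p\in C$ and a local section of $N\to N/T$ through $p$. Let $g(q)\in T$ be the element that moves $q$ into the section. If $w_i>0$, the function $(g,q)\mapsto\xi_i(gq)$ is a combination of monomials in $\xi(q)$ of weight at least $w_i$, with analytic coefficients. Hence the invariant function $\xi_i(g(q)q)$ has order at least $w_i$. It has the same differential at $p$ as $\xi_i$, since $\xi_i$ vanishes on the orbit of $p$. So the coordinates of positive weight may be replaced by functions on $N/T$. Thus $C$ is locally the product of $T$ and a weighted center $C/T$, and this proves the second assertion.

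We now prove that the new action is diagonal. This is clear at the points where $s>0$. For the other points, take $p\in C$ and a normal system at $p$. Let $I_c$ be the ideal of germs of functions of the parameters that have order at least $c$. It is stable under $\ft$, and therefore under $\partial_{t_1},\ldots,\partial_{t_l}$.

For $f\in I_c$ and a character $\chi$ of $\ft_0$, let $f_\chi$ be the sum of the terms of the Taylor series of $f$ that involve only $\bar t$ and have character $\chi$. This is a joint eigencomponent of $f$ for $\ft_0$ and the operators $(t_i-t_i(p))\partial_{t_i}$, $i\le l$. All these operators preserve $I_c$. So $f_\chi$ belongs to $I_c$ modulo every power of the maximal ideal, and hence $f_\chi\in I_c$.

If $a_i>0$, the parameter $z_i$ of the prepared chart vanishes on the orbit of $p$. So its differential at $p$ is the sum of the differentials of the $(z_i)_\chi$, and one of these functions can replace $z_i$. We do this for each such $i$ in turn. We replace the boundary coordinates by those of the normal system. We replace the free parameters of weight zero by translates of $t_1,\ldots,t_l$ and by suitable members of $\bar t$.

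The center is now given by a chart whose parameters $t_j$ form a diagonal system, up to translation of $t_1,\ldots,t_l$. On $N'$, the parameter $t_j'$ has character $(\chi_j,\delta w_j)$, and $s$ has character $(0,-1)$. At a point of $N'$ over $p$ with $s=0$, the functions $t_1,\ldots,t_l$ are non-zero. Each $u_j'$ is either non-zero or a boundary coordinate, and $s$ is a boundary coordinate. The characters of these functions span the dual of the Lie algebra of $T'$.
\end{proof}

\begin{lema}\label{lem:quotient}
Assume that the action is diagonal, and let $p\in N$. There is a local section $S$ of $N\to N/T$ through $p$, with coordinates as in Theorem \ref{th:main}, such that the following holds. Along $S$, the projection maps the leafwise fields isomorphically onto the module generated by the $\partial_{x_i}$ and the $\theta_l$. If $p$ is elementary, the projection $\bar v$ of $v$ has one of the three forms in Theorem \ref{th:main}(b).
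\end{lema}
\begin{proof}
Take a normal system at $p$, and a basis $\zeta_1,\ldots,\zeta_m$ of $\ft_0$ on which all characters are integers. The vectors $\zeta_i(p)$ are independent and tangent to the leaf, so $m\le2$. Choose centered leaf coordinates $x_1,x_2$ with $\zeta_i(p)=\partial_{x_i}$, and put
$$
S=\{t_i=t_i(p)\text{ for }i\le l,\quad x_1=\cdots=x_m=0\}.
$$
This is a local section, with coordinates $\bar t$ and $x_j$ for $j>m$.

We have $\zeta_i=\theta_i+E_i$, where $\theta_i$ is diagonal in $\bar t$, and $E_i$ is leafwise with $E_i(p)=\partial_{x_i}$. The rank condition in Theorem \ref{th:main}(a) holds because the characters of the boundary coordinates span $\ft_0^*$. The projection kills $\zeta_i$. It therefore sends the basis $E_i$ $(i\le m)$, $\partial_{x_j}$ $(j>m)$ of the leafwise fields to $-\theta_i$, $\partial_{x_j}$. This proves the first assertion. It also proves the second one when $m=0$ or $v(p)\ne0$.

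Suppose that $m\ge1$ and that $v=A\partial_{x_1}+B\partial_{x_2}$ vanishes at the elementary point $p$. Then $v$ vanishes along the orbit of $p$, so its linear part on the leaf kills $\partial_{x_1},\ldots,\partial_{x_m}$. As this linear part is not nilpotent, we get $m=1$ and $\partial_{x_2}B(p)\ne0$. The coefficient of $\partial_{x_2}$ in $\bar v$ is $B-A\,(E_1x_2)/(E_1x_1)$. Both $A$ and $E_1x_2$ vanish at $p$, so this coefficient has the same non-zero derivative with respect to $x_2$. It only remains to renumber the coordinates.
\end{proof}

\subsection{Proof of the Main Statement}

We start with $N_0=M_0=M$ and the trivial group $T_0$. Suppose that we have constructed a family $N_i$, with vector field $v_i$ and a diagonal action of $T_i$. Suppose also that $M_i=N_i/T_i$ is obtained from $M_0$ by $i$ weighted blowing-ups.

\strut

{\em Step 1: the next blowing-up.} The invariant descends to $M_i$, and the inverse image $L_i\subset M_i$ of $L$ is compact. By Proposition \ref{prop:optimal}, every point has a neighbourhood on which $\inv$ is at least its value at that point. Hence $\inv$ has a minimum $\iota_i$ on $L_i$, and $\inv\ge\iota_i$ on a neighbourhood of $L_i$. Since $M_i\to M_0$ is proper, we may shrink $M_0$ around $L$ so that $\inv\ge\iota_i$ on all of $M_i$.

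If $\iota_i=\infty$, we stop. Otherwise we use the canonical center to define $N_{i+1}=N_i'$, $v_{i+1}=v_i'$ and $T_{i+1}=T_i\times\R_{>0}$. By Lemma \ref{lem:equiv}, the new action is diagonal and $M_{i+1}\to M_i$ is a weighted blowing-up with closed smooth center.

\strut

{\em Step 2: termination.} By Proposition \ref{prop:increase}, $\iota_{i+1}>\iota_i$. The number of positive entries of $\iota_i$ is the codimension of the canonical center. This center is $T_i$-invariant, so the number is at most $\dim M_i=\dim M$. By Lemma \ref{lem:acc}, the process stops at some index $r$, and then every point of $N_r$ is elementary. By Proposition \ref{prop:increase} again, no center meets the inverse image of the elementary points of $M_0$. Hence $\sigma$ is an isomorphism over these points.

\strut

{\em Step 3: the local forms.} The map $N_i\to M_0$ factors through $M_i$ and sends leaves into fibres of $\pi$. Outside the boundary, $M_i\to M_0$ is a local isomorphism, and the two fields given by Lemma \ref{lem:quotient} are independent. They therefore span the tangent planes of the fibres. This proves (a) on every $M_i$.

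Let $s_1,\ldots,s_r$ be the pull-backs to $N_r$ of the functions $s$ introduced at the successive steps. Let $\delta_1,\ldots,\delta_r$ be the corresponding integers, and put $\phi=\prod_is_i^{\delta_i}$. The field $\phi\,v_r$ projects to $v$. Locally, $\phi$ is a monomial in the boundary coordinates times a positive unit, since this class of functions is preserved by each pull-back. Restricting to the section $S$ of Lemma \ref{lem:quotient}, we obtain $\sigma^*v=\phi\,\bar v$, where $\bar v$ has one of the three required forms. This proves (b) and completes the proof of Theorem \ref{th:main}. \qed

\end{document}
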